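# Semi-random planted clique via the perceptron

Claude

*Autonomous unpublished manuscript*

**Abstract.** Buhai, Kothari and Steurer used the sum-of-squares hierarchy to recover planted cliques of size $n^{1/2+\varepsilon}$ in the Feige–Kilian model in time $n^{O(1/\varepsilon)}$. We give a short elementary proof of their theorem in the full model, including adversarial edge deletions. The algorithm is a perceptron with two update rules, and the analysis is a mistake bound followed by a double count. Running the same procedure for a second round recovers cliques of size $C\sqrt{n\log n}$ in deterministic polynomial time. This answers a question of Błasiok, Buhai, Kothari and Steurer.

## 1. Introduction

### The model

Let $V=[n]$, let $S\subseteq V$ have size $k$, let $0\le p<1$, and put $q=1-p$. Draw independent Bernoulli($p$) variables $A_{uv}$ for $u\in S$ and $v\notin S$. Call a graph $G$ on $V$ *admissible* if

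- $S$ is a clique of $G$, and
- every edge $uv$ of $G$ with $u\in S$ and $v\notin S$ has $A_{uv}=1$.

These are the graphs that the adversary of Feige and Kilian [FK] can produce. After seeing $A$, it deletes any edges leaving $S$ and chooses the graph on $V\setminus S$ freely.

An algorithm receives $G$, $k$ and $p$. It *recovers $S$ with list size $m$* if, with probability at least $0.99$ over $A$, for every admissible $G$ it outputs at most $m$ cliques of size $k$, one of which is $S$.

### Previous results

McKenzie, Mehta and Trevisan [MMT] recover $S$ when $k\ge Cn^{2/3}/q$, following work of Charikar, Steinhardt and Valiant [CSV] on the model without deletions. Steinhardt [St] gave an information-theoretic lower bound for $k=o(\sqrt n)$.

The main theorem of Buhai, Kothari and Steurer [BKS, Theorems 1.2 and 5.6] recovers $S$ with list size $(1+o(1))n/k$ in two regimes.

**(I)** In time $n^{O(1/\varepsilon)}$ when $p=1/2$ and $k\ge n^{1/2+\varepsilon}$. For general $p$ and small enough $\varepsilon$, the condition is $k\ge n^{1/2+\varepsilon}/q^{1/\varepsilon}$.

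**(II)** In polynomial time when $k\ge\max\{Cn^{2/3}p^{1/3}/q^{2/3},\ \tilde O(\sqrt n)\}$ and $p,q\ge n^{-1+\Omega(1)}$.

Statement (I) is their main contribution. Their proof builds sum-of-squares certificates against unbalanced bicliques and then rounds a pseudo-distribution of degree $O(1/\varepsilon)$. To my knowledge, it is the only previous proof of (I).

Simpler algorithms are known when the adversary may not delete edges leaving $S$. For $p=1/2$, the greedy algorithm of Błasiok, Buhai, Kothari and Steurer [BBKS] then works for $k\ge C\sqrt n\log^2 n$. Guruswami and Wang [GW] improved its analysis to $k\ge C\sqrt{n\log n}$. These results do not imply (I). Indeed, [BBKS] ask whether any efficient algorithm tolerates deletions at $k=\tilde O(\sqrt n)$.

### What is new

**Theorem 1.** *There are an absolute constant $C$ and a deterministic polynomial-time algorithm that recovers $S$ with list size*
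$$\frac nk\Big(1+\frac{10\,n\ln n}{qk^2}\Big)$$
*whenever*
$$\textbf{(a)}\quad k\ge C\sqrt{n\ln n}\,/\,q^{20}\qquad\text{or}\qquad \textbf{(b)}\quad k\ge C\,(n/q)^{2/3}.$$

This contains both (I) and (II). For large $n$:

- The hypothesis of (I) implies (a), for every $\varepsilon>0$ when $p=1/2$, and for every $\varepsilon\le1/20$ in general.
- The hypothesis of (II) implies (b) when $p\ge1/2$. It implies (a) when $p<1/2$, with $\sqrt n\ln n$ as the $\tilde O(\sqrt n)$ term.

In each case the list size is $(1+o(1))n/k$.

Part (a) strengthens (I) and answers the question of [BBKS]. Its proof, in Sections 2–5, uses no sum-of-squares reasoning, semidefinite programming or random matrix theory. The algorithm only adds, clips and sorts vectors and takes inner products. The running time is a large polynomial, and no constant has been optimized.

Part (b) is needed only to cover (II) when $q$ is polynomially small. It has a separate short proof in Section 6, using one basic semidefinite program.

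### The idea

For each small vertex set $T$, a perceptron looks for a vector $h_T$ with two properties. It should have a large sum on every $k$-subset of the common neighborhood of $T$, and it should have small inner products with the vectors found earlier.

The vectors $h_T$ with $T\subseteq S$ all have a large sum on $S$, so they cannot be nearly orthogonal. This forces the perceptron to make many corrections. On the other hand, the random edges *before deletion* define a vector that satisfies almost all the constraints, apart from those given by $k$-sets close to $S$. So the perceptron makes few corrections unless it runs into a set close to $S$. It must therefore run into one.

The product vectors of Section 2 and the device of squaring a sum of vectors come from [BKS]. Lemma 2 is the argument of [GW], which follows [BBKS] and Wootters [W]. Lemma 3 is a form of the classical perceptron bound [N, FS]. Lemma 5 is the usual cleanup [MMT, BKS]. All three lemmas are proved below. The new parts are the algorithm and the counting argument of Section 4.

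**Notation.** Write $Q=[-1,1]^V$ and $h(X)=\sum_{v\in X}h(v)$. Let $N[v]$ be the closed neighborhood of $v$ in $G$, and let $N(T)=\bigcap_{u\in T}N[u]$. A $k$-set $X$ is *close* if $|X\setminus S|\le qk/5$. Since $k\le n$, taking $C$ large ensures that $n$ is large.

## 2. The hidden vectors

Fix an integer $r\ge1$, and put
$$\tau=\big\lceil 1000\sqrt{rn\ln n}\,\big\rceil,\qquad \theta=2\sqrt{\tau k}.$$
Through Section 4 we assume that
$$q^{2r+2}k\ge400\,\tau. \tag{1}$$
This gives $12\sqrt n\le\tau\le\theta\le q^{r+1}k/10\le n$.

Call an $r$-set $T$ *good* if $T\subseteq S$. For good $T$, define $z_T\in Q$ by
$$z_T(v)=\prod_{u\in T}(A_{uv}-p)\quad(v\notin S),\qquad z_T(v)=0\quad(v\in S).$$
These vectors appear only in the analysis. In every admissible graph, a good $T$ satisfies
$$S\subseteq N(T),\qquad\text{and}\qquad z_T(X)=q^r\,|X\setminus S|\ \text{ for all }X\subseteq N(T). \tag{2}$$
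Until Section 5, this is all we use about $G$.

**Lemma 2.** *With probability at least $0.995$, every $h\in Q$ has $\langle z_T,h\rangle>\tau$ for fewer than $n$ good sets $T$.*

We use two textbook inequalities, in which the $\sigma_i$ are independent uniform signs.

- *Symmetrization and contraction* [SB, Lemmas 26.2 and 26.9]. For i.i.d. variables $Y_i$ and a class of uniformly bounded functions $f$,
$$\mathbb E\sup_f\sum_i\big(|f(Y_i)|-\mathbb E|f(Y_i)|\big)\le2\,\mathbb E\sup_f\sum_i\sigma_if(Y_i).$$
- *The maximal inequality* [SB, Lemma 26.8]. For $a_1,\dots,a_M\in[-1,1]^n$, we have $\mathbb E\max_j\langle\sigma,a_j\rangle\le\sqrt{2n\ln M}$.

*Proof of Lemma 2.* For weights $w$ on the good sets, let $f_w=\sum_Tw_Tz_T$. For fixed $v$, the variables $z_T(v)$ are bounded by $1$, and $\mathbb E\,z_T(v)z_U(v)=0$ when $T\ne U$. Hence $\mathbb E|f_w(v)|\le\|w\|_2$, and so $\mathbb E\|f_w\|_1\le n\|w\|_2$. Put
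$$D=\max_{\|w\|_1\le1}\big(\|f_w\|_1-\mathbb E\|f_w\|_1\big)\ \ge0.$$
The columns $(A_{uv})_{u\in S}$ are i.i.d., so the two inequalities give
$$\mathbb ED\le2\,\mathbb E\max_{\|w\|_1\le1}\langle\sigma,f_w\rangle=2\,\mathbb E\max_T|\langle\sigma,z_T\rangle|\le2\sqrt{2n\ln(2n^r)}\le4\sqrt{rn\ln n}.$$
By Markov's inequality, $D\le800\sqrt{rn\ln n}$ with probability at least $0.995$.

On this event, suppose some $h\in Q$ has $\langle z_T,h\rangle>\tau$ for $n$ good sets. Let $w$ be the uniform distribution on those sets. Then
$$\tau<\langle f_w,h\rangle\le\|f_w\|_1\le\sqrt n+D\le\tau,$$
a contradiction. ∎

## 3. The algorithm

To *step in direction* $a\in Q$ means to replace $h$ by $h+(\tau/n)a$ and then clip each coordinate to $[-1,1]$. The following procedure takes a family $\mathcal T$ of $r$-subsets of $V$, in any order.

> **Scan($\mathcal T$).** For each $T\in\mathcal T$ in turn, set $h=0$ and $R_T=\{T\}$. Apply the following rules for as long as either one applies.
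>
> **Rule 1.** If some $k$-set $X\subseteq N(T)$ has $h(X)<\theta$, then *record* $X$ and step in direction $\mathbf 1_X$.
>
> **Rule 2.** If some earlier $U\in\mathcal T\setminus R_T$ has $\langle h,h_U\rangle>2\tau$, then add $U$ to $R_T$ and step in direction $-h_U$.
>
> When neither rule applies, set $h_T=h$.

To test Rule 1, take the $k$ vertices of $N(T)$ on which $h$ is smallest. Rule 2 is used at most once for each pair $(T,U)$.

Given $z\in Q$, call a step from $h$ in direction $a$ *bad for $z$* if $\langle a,z-h\rangle<\tau$.

**Lemma 3.** *Fix $T\in\mathcal T$ and $z\in Q$. If $b$ of the first $t$ steps taken for $T$ are bad for $z$, then $t+1\le(n+b\sqrt n)/2$.*

*Proof.* Let $\eta=\tau/n$. Clipping does not increase the distance to $z$. So one step changes $\|h-z\|_2^2$ by at most
$$\eta^2n-2\eta\langle a,z-h\rangle=\eta\big(\tau-2\langle a,z-h\rangle\big).$$
If the step is not bad, this is at most $-\eta\tau$. If it is bad, this is at most $-\eta\tau+6\eta n$, because $\langle a,z-h\rangle\ge-2n$ and $\tau\le n$.

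The squared distance starts at no more than $n$ and stays nonnegative. Hence $t\eta\tau\le n+6\eta nb$, which gives
$$t\le\frac{n^2}{\tau^2}+\frac{6nb}{\tau}\le\frac n{144}+\frac{b\sqrt n}2 .\qquad∎$$

**Running time.** Apply Lemma 3 with $z$ the all-ones vector. No Rule 1 step is bad, since $k-h(X)>k-\theta\ge\tau$. So $b\le|\mathcal T|$, and each $T$ takes at most $n+\sqrt n\,|\mathcal T|$ steps.

While the $i$-th member of $\mathcal T$ is processed, all coordinates are integer multiples of $n^{-i}$. Also $\theta^2$ is an integer. Thus Scan runs in exact arithmetic in time polynomial in $n$ and $|\mathcal T|$.

## 4. A close set is recorded

Assume the event of Lemma 2. Write $g(\mathcal T)$ for the number of good sets in a family $\mathcal T$.

**Proposition 4.** *Suppose Scan($\mathcal T$) records no close set. Then, with sums over the good $T\in\mathcal T$,*
$$\sum_T|R_T|\le n^{3/2}\,|\mathcal T|, \tag{3}$$
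$$\sum_Tg(R_T)\ge g(\mathcal T)^2/\sqrt n. \tag{4}$$
*In particular, since $g(R_T)\le|R_T|$,*
$$g(\mathcal T)^2\le n^2\,|\mathcal T|. \tag{5}$$

*Proof of (3).* For good $T$, let $b_T$ be the number of steps taken for $T$ that are bad for $z_T$.

No Rule 1 step is bad for $z_T$. Its set $X$ is not close, so (2) gives
$$z_T(X)-h(X)>q^{r+1}k/5-\theta\ge\theta\ge\tau.$$
A Rule 2 step has $\langle-h_U,z_T-h\rangle>2\tau-\langle z_T,h_U\rangle$, so it can be bad only if $\langle z_T,h_U\rangle>\tau$. By Lemma 2, each $U\in\mathcal T$ has this property for fewer than $n$ good sets $T$. Hence $\sum_Tb_T\le n|\mathcal T|$.

Each step adds at most one member to $R_T$, so Lemma 3 gives $|R_T|\le(n+b_T\sqrt n)/2$. Summing over the good $T$ proves (3).

*Proof of (4).* Let $g=g(\mathcal T)$, and let $s=\sum_Th_T$, summed over the good $T\in\mathcal T$. For each such $T$ we have $S\subseteq N(T)$, and Rule 1 does not apply to $h_T$. So $h_T(S)\ge\theta$. By Cauchy–Schwarz,
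$$\|s\|_2^2\ge s(S)^2/k\ge g^2\theta^2/k=4\tau g^2.$$

Now expand $\|s\|_2^2$ over ordered pairs $(T,U)$ of good sets. If $U\notin R_T$ and $T\notin R_U$, then $T\ne U$, and $\langle h_T,h_U\rangle\le2\tau$ because Rule 2 did not apply when the later set finished. There are at most $2\sum_Tg(R_T)$ other pairs, and each contributes at most $n$. Therefore
$$4\tau g^2\le\|s\|_2^2\le2\tau g^2+2n\sum_Tg(R_T).$$
Since $\tau\ge\sqrt n$, this proves (4). ∎

From now on, let $\mathcal T$ be the family of all $r$-subsets of $V$. Then $|\mathcal T|\le n^r$ and $g:=g(\mathcal T)=\binom kr\ge(k/r)^r$.

**One round reaches $n^{1/2+\varepsilon}$.** Let $p=1/2$, $k\ge n^{1/2+\varepsilon}$ and $r=\lceil2/\varepsilon\rceil$, so that (1) holds for large $n$. If Scan($\mathcal T$) recorded no close set, (5) would give $k\le r\,n^{1/2+1/r}$. This is false for large $n$. So a close set is recorded in time $n^{O(1/\varepsilon)}$. With the cleanup of Section 5, this already proves [BKS, Theorem 1.2].

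**Two rounds reach $\sqrt{n\log n}$.** Assume (a) and take $r=9$, so that (1) holds. Run Scan($\mathcal T$). Then run a fresh Scan($R_T$) on each family $R_T$ that the first scan produced. This takes polynomial time.

Suppose none of these scans records a close set. Apply (4), then Cauchy–Schwarz, then (5) for each family $R_T$, and finally (3). With sums over good $T$, we get
$$\frac{g^4}{n}\le\Big(\sum_Tg(R_T)\Big)^2\le g\sum_Tg(R_T)^2\le g\,n^2\sum_T|R_T|\le g\,n^{7/2}\,n^9.$$
Thus $g\le n^{9/2}$. But $g\ge(k/9)^9>n^{9/2}$, a contradiction. So a close set is recorded.

## 5. From a close set to a short list

Each of (a) and (b) implies $qk^2\ge16\,n\ln n$, and hence $qk\ge16\ln n$. Put $L=\lceil4(\ln n)/q\rceil\le5(\ln n)/q$.

**Lemma 5.** *With probability at least $1-2/n$, both of the following hold.*

1. *Every $v\notin S$ has $\sum_{u\in S}A_{uv}\le(1-q/2)k$.*
2. *In every admissible graph, every $k$-clique $K\ne S$ has $|K\cap S|\le L$.*

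*When they hold, any list of $k$-sets that includes a close set can be converted in polynomial time into a list as in Theorem 1.*

*Proof.* By the Chernoff bound, item 1 fails with probability at most $ne^{-qk/8}\le1/n$.

For item 2 and each $j\ge1$, at most $n^{2j}$ sets $K$ of size $k$ have $|K\setminus S|=j$. If $|K\cap S|>L$, then $K$ can be a clique only if at least $Lj$ specified entries of $A$ equal $1$. This has probability at most $e^{-qLj}\le n^{-4j}$. So item 2 fails with probability at most $\sum_{j\ge1}n^{-2j}\le1/n$.

Replace each listed set $X$ by the $k$ vertices $v$ with the largest values of $|N[v]\cap X|$. Suppose $X$ is close. For $v\in S$, this value is at least $(1-q/5)k$. For $v\notin S$, it is at most $(1-q/2)k+qk/5$, which is smaller. So $X$ is replaced by $S$.

Discard the sets that are not cliques. Among the rest, greedily choose a maximal family whose pairwise intersections have size at most $L$. By item 2, this family contains $S$.

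Let the family have $m$ members, and let $d_v$ of them contain $v$. Then
$$\frac{(mk)^2}{n}\le\sum_vd_v^2\le mk+m^2L.$$
Since $nL/k^2\le1/2$, it follows that
$$m\le\frac{n/k}{1-nL/k^2}\le\frac nk\Big(1+\frac{10\,n\ln n}{qk^2}\Big).\qquad∎$$

Apply Lemma 5 to the sets recorded in Section 4. The total failure probability is at most $0.005+2/n\le0.01$. **This proves Theorem 1(a), and with it (I).**

## 6. Part (b)

By Lemma 5, it again suffices to find a polynomial-size list that includes a close set. We use a variant of the semidefinite program and exchange argument of [MMT]. Centering the vectors gives the required dependence on $q$.

Let $\xi$ be the $k\times(n-k)$ matrix with entries $\xi_{uv}=A_{uv}-p$. We use one standard bound [LR, Theorem 5.2]. If an $n$-vertex random graph has independent edges, each of probability at most $d/n$ with $d\ge\ln n$, then with probability at least $1-1/n$ its centered adjacency matrix has operator norm $O(\sqrt d)$.

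Condition (b) and $k\le n$ give $qn\ge\sqrt n$. Applying the bound to the graph of pairs with $A_{uv}=0$ gives $\|\xi\|=O(\sqrt{qn})$. Assume this and the event of Lemma 5. The failure probability is at most $3/n$.

Consider the following program over symmetric $V\times V$ matrices:
$$\text{maximize }\sum_{u,v}M_{uv}\quad\text{subject to}\quad M\succeq0,\quad0\le M_{uv}\le1,\quad M_{uv}=0\ \text{ if }v\notin N[u].$$
Let $B$ be the adjacency matrix of $G$. In the space of free entries, the feasible set is bounded and contains a ball of inverse-polynomial radius around $I/2+B/(4n)$. So the ellipsoid method [GLS] finds, in polynomial time, a feasible $M$ whose value is within $1$ of the optimum. For each row of $M$, list the positions of its $k$ largest entries.

To analyze this list, put
$$\alpha=\sum_{u,v\in S}(1-M_{uv}),\qquad\beta=\sum_{u\in S,\ v\notin S}M_{uv}.$$
Setting the $S\times S$ block to all ones and the two cross blocks to zero keeps $M$ feasible. It changes the value by $\alpha-2\beta$, so $\alpha\le2\beta+1$.

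Write $M_{uv}=\langle x_u,x_v\rangle$ with $\|x_u\|\le1$, and let $\bar x=\frac1k\sum_{u\in S}x_u$. Then
$$\sum_{u\in S}\|x_u-\bar x\|^2\le k-k\|\bar x\|^2=\alpha/k.$$
The numbers $\langle\bar x,x_v\rangle$ for $v\notin S$ are nonnegative and sum to $\beta/k$. Item 1 of Lemma 5 says that $\sum_{u\in S}\xi_{uv}\le qk/2$. Finally, $\xi_{uv}=q$ whenever $M_{uv}\ne0$. Summing over $u\in S$ and $v\notin S$, we obtain
$$q\beta=\sum_{u,v}\xi_{uv}\langle x_u-\bar x,x_v\rangle+\sum_v\Big(\sum_u\xi_{uv}\Big)\langle\bar x,x_v\rangle\le\|\xi\|\sqrt{\frac{\alpha n}{k}}+\frac{q\beta}2.$$
Hence $\beta^2\le O\big(n^2/(qk)\big)\cdot(2\beta+1)$. It follows that $\beta$, and therefore $\alpha+\beta$, is $O(n^2/(qk))$.

The rows $M_u$ satisfy $\sum_{u\in S}\|M_u-\mathbf 1_S\|_1=\alpha+\beta$. So some $u\in S$ has
$$\|M_u-\mathbf 1_S\|_1=O\big(n^2/(qk^2)\big)\le qk/5,$$
where the last inequality is (b) with $C$ large.

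Let $X$ be the set listed for this row. Pair each $v\in X\setminus S$ with a distinct $v'\in S\setminus X$. Since $M_{uv}\ge M_{uv'}$, each pair contributes $M_{uv}+1-M_{uv'}\ge1$ to $\|M_u-\mathbf 1_S\|_1$. So $|X\setminus S|\le qk/5$, and $X$ is close. **This proves Theorem 1(b), and completes the proof of (II).** ∎
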